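# Competing bootstrap processes on the lattice $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the competing bootstrap percolation model of Garetto, Leonardi and Torrisi on $\mathbb Z^d$. Red and black seeds are scattered with small densities $p$ and $\alpha p$, and a white node takes a color once that color leads among its neighbors by at least $r$.

We determine the outcome as $p\to0$ for every $d\ge2$, every $r$ and every $\alpha<1$. For $2\le r<d$ the denser color wins, however close $\alpha$ is to one. The nodes that never turn red form only finite clusters, and to first order they are just the black seeds. For $r=1$ the colors share the lattice in proportion to their seeds. For $r\ge d$ neither color spreads.

The main step is to show that, for $r<d$, sparse obstacles of unbounded size do not change the sharp metastability constant of bootstrap percolation. This also gives the sharp activation time of polluted bootstrap percolation in these dimensions.

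## 1. Introduction

In $r$-neighbor bootstrap percolation some nodes of a graph, the seeds, are active at the start, and any node with at least $r$ active neighbors becomes active for good. The model goes back to Chalupa, Leath and Reich [6]. On $\mathbb Z^d$ with $2\le r\le d$, seeds of any density $p>0$ activate every node [24, 23], but growth starts only from very rare places. The distance between these places was estimated in [1, 4, 5] and determined sharply in [17, 3, 2]. It is an $(r-1)$-fold exponential of $(\lambda+o(1))p^{-1/(d-r+1)}$, with an explicit constant $\lambda=\lambda(d,r)$.

Garetto, Leonardi and Torrisi [11] introduced a version with two colors that inhibit each other, building on the analysis of $G(n,p)$ in [18]. They proved that on $G(n,p)$, in the super-critical regime, a color with a constant factor more seeds takes almost every node. Their proof follows the two populations through differential equations. On a lattice the problem is different. The winner has to travel an at least exponentially long way, through ground already holding the seeds and droplets of the loser.

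Each color thus meets the other as an obstacle, which links the model to *polluted* bootstrap percolation, where some nodes are permanently closed. When $r=d$, a density of closed nodes far below $p$ stops the growth. This was shown by Gravner and McDonald [15] for $d=2$ and by Gravner, Holroyd and Sivakoff [14] for $d=3$; general $d$ is treated by Ding, Yang and Zhuang [7]. For $r<d$, Morris [21] conjectured that a small density of closed nodes never stops the growth, and Gravner and Holroyd [13] proved this for $r=2$. Survival alone does not decide a race, however. To separate densities $p$ and $0.99p$ one needs the time of the growth, including the constant $\lambda$. Moreover, the obstacles are dependent, have unbounded sizes, and are growing themselves.

Other competing growth models on lattices include the two-type Richardson model [16], multitype threshold growth [12] and two-stage bootstrap percolation [9]. In the first two, a finite nucleus of each type grows unaided.

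Our main contribution is to prove that the denser color wins on $\mathbb Z^d$ whenever $2\le r<d$, and to identify its time of arrival and the final density of the loser. No other threshold has this property. The proof adds layers to a box by induction on dimension, as in Schonmann [23], and counts helping seeds as in [17, 3]. Its central device is a self-improvement principle: after a layer is added, the inactive nodes left behind are either widespread or very close to obstacles. Errors therefore do not accumulate from layer to layer. The principle rests on a reflection argument and on the dual construction of surfaces from [8], which was brought to bootstrap percolation in [13]. Obstacles are organized by scale in the manner of Gács [10].

Section 2 defines the model and states the results, and Section 3 sets up the obstacles. Sections 4 and 5 treat one color among fixed obstacles. Sections 6 and 7 treat the competition. Routine proofs and the thresholds $r=1$ and $r\ge d$ are in the appendices.

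## 2. Model and Main Results

### 2.1 Notation

Unspecified limits are as $p\to0$. A probability is *negligible* if it is $O(p^M)$ for every $M$.

Two nodes are neighbors if they differ by some $\pm e_i$. Paths and clusters (connected components) refer to this adjacency. Distances and diameters are measured in the maximum norm. We write $X^{+t}$ for the set of nodes within distance $t$ of $X$, and put $\Lambda_n=\{0\}^{+n}$ and $\mathbf 1=(1,\dots,1)$. Inequalities between nodes are coordinatewise. The $k$-fold iterates of $\exp$ and $\log$ are $\exp_{(k)}$ and $\log_{(k)}$.

For $2\le r\le d$ let $\kappa=d-r+1$. For $u\in[0,1]$ let $\beta(u)$ be the larger root of
$$\beta^2=v\beta+(1-v)u,\qquad\text{where } v=1-(1-u)^{r-1}. \tag{2.1}$$
Define
$$g(z)=-\log\beta(1-e^{-z}),\qquad \lambda=\int_0^\infty g(z^\kappa)\,dz,\qquad N_a(p)=\exp_{(r-1)}\big(ap^{-1/\kappa}\big).$$
The function $g$ is decreasing, and $\lambda$ is the finite constant $\lambda(d,r)$ of [2, 3].

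### 2.2 Model description

Fix $d\ge2$, $r\ge1$ and $\alpha\in(0,1]$. The dynamics are those of [11].

- **Node states.** Each node of $\mathbb Z^d$ is red ($R$), black ($B$) or white.
- **Initial condition.** Independently, each node is a red seed with probability $p_R=p$, a black seed with probability $p_B=\alpha p$, and white otherwise.
- **Activation mechanism.** Each node wakes up at the times of its own rate-one Poisson process. A white node that wakes up takes color $S$ if its neighbors of color $S$ outnumber those of the other color by at least $r$.
- **Irreversibility.** Red and black nodes never change.

Let $\phi_S$ be the probability that the origin eventually has color $S$. Let $\tau\in[0,\infty]$ be the time at which it turns red.

### 2.3 Main results

**Theorem 2.1 (the denser color wins).** *Let $2\le r<d$ and $\alpha<1$.*

*(i) $\alpha p\le\phi_B\le1-\phi_R\le\alpha p+O(p^{3/2})$.*

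*(ii) For all small $p$, almost surely every cluster of nodes that never turn red is finite.*

*(iii) For every $\varepsilon\in(0,\lambda)$, $\ \mathbb P\big(N_{\lambda-\varepsilon}(p)\le\tau\le N_{\lambda+\varepsilon}(p)\big)\to1$.*

Black alone would fill the lattice. In competition it gains nothing to first order, and it does not even change the constant in the arrival time of red.

**Theorem 2.2 (the other thresholds).** *Let $\alpha\le1$.*

*(i) If $r=1$, then $\phi_R\to1/(1+\alpha)$ and $\phi_B\to\alpha/(1+\alpha)$.*

*(ii) If $r\ge d$, then $\phi_R\to0$ and $\phi_B\to0$.*

This theorem is much easier and is included to complete the picture. Part (i) follows the Voronoi heuristic made rigorous for other rules in [12]. Part (ii) is a consequence of the blocking phenomenon of [15, 14, 7], and we give a short direct proof.

| Threshold | Red density $\phi_R$ | Black density $\phi_B$ | Behavior for $\alpha<1$ |
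|---|---|---|---|
| $r=1$ | $\to 1/(1+\alpha)$ | $\to\alpha/(1+\alpha)$ | proportional sharing |
| $2\le r<d$ | $1-(1+o(1))\alpha p$ | $(1+o(1))\alpha p$ | the denser color wins |
| $r\ge d$ | $\to0$ | $\to0$ | deadlock |

The method also gives the sharp time in the polluted model. There each node is independently closed with probability $q$ or a seed with probability $p$. In each round, every non-closed node with at least $r$ active neighbors becomes active.

**Theorem 2.3 (closed nodes do not change the constant).** *Let $2\le r<d$, and let $\tau'$ be the round in which the origin becomes active. For every $\varepsilon\in(0,\lambda)$ there is $q_0>0$ such that*
$$\liminf_{p\to0}\ \inf_{q\le q_0}\ \mathbb P\big(N_{\lambda-\varepsilon}(p)\le\tau'\le N_{\lambda+\varepsilon}(p)\big)\ge1-\varepsilon .$$

**Remark 2.4.** The proof of Theorem 2.1(i) only involves a cube of side $N_{\lambda+\varepsilon}(p)$, with $\varepsilon>0$ arbitrary. It therefore holds on a torus of side $N$ whenever $p$ exceeds the critical density $(\lambda/\log_{(r-1)}N)^\kappa$ by a constant factor. This is the counterpart of the super-critical regime of [11].

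**Remark 2.5.** Parts (ii) and (iii) of Theorem 2.1 use only two features of the rule. A node needs $r$ neighbors of a color in order to take it, and it does take it on waking if it has $r$ such neighbors and none of the other color. Both parts hold for every rule with these features.

### 2.4 Illustration of the results

Take $r=2$ and $p_B=0.99\,p$. On $\mathbb Z^2$ almost every node stays white. On $\mathbb Z^3$ almost every node turns red, at time $\exp((\lambda+o(1))/\sqrt p)$ with $\lambda\approx0.9924$. For $r=3$ the deadlock persists on $\mathbb Z^3$, while on $\mathbb Z^4$ red arrives at time $\exp\exp((\lambda+o(1))/\sqrt p)$ with $\lambda\approx0.8810$. The values of $\lambda$ are from [2].

## 3. Obstacle Representation and Preliminary Results

In Sections 3–7 we assume $2\le r<d$, except that Section 3.2 holds for all $r$.

### 3.1 Obstacle systems and boxes

Fix an integer $w\ge100\,d\,8^d$. For $j\ge0$ and integers $1\le t\le5d$ put
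$$w_j=2^jw,\qquad L_0=1,\qquad L_j(t)=w_j^{\,t}L_j,\qquad L_{j+1}=L_j(5d).$$
A *$j$-cell* is a translate of $\{0,\dots,L_j-1\}^d$ by an element of $L_j\mathbb Z^d$.

An *obstacle system* is a sequence of sets $P_j\subset\mathbb Z^d$ such that each $(j+1)$-cell contains at most one node of $P_j$. We use it at several degrees of enlargement:
$$Z_j^t=P_j^{+L_j(t)},\qquad Z^t=\bigcup_{j\ge0}Z_j^t .$$
Note that $(Z^t)^{+1}\subseteq Z^{t+1}$. Counting cells gives:
$$\text{a set of diameter at most }L_{j+1}\text{ meets at most }4^d\text{ of the cubes that make up }Z^t_j. \tag{3.1}$$

A *$k$-box* is a product of $d$ finite integer intervals with $k$ designated *long* axes. Along the other, *short*, axes the intervals are single points. The *sides* are the cardinalities of the $k$ long intervals, and the *width* is the smallest side. A box is a *cube* if its sides are equal, a *near-cube* if they differ by at most one, and *balanced* if none exceeds twice the width.

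A box of width $n$ is *$t$-regular* if it is disjoint from $Z_j^t$ whenever $L_j(t)>n$. In words, it meets only obstacles much smaller than itself. Put $\eta=12\cdot4^d/w\le1/4$.

**Lemma 3.1.**

*(a) A $t$-regular box is $t'$-regular for $t'\le t$.*

*(b) If $x\notin Z^{t+1}$, every box of width $n$ contained in $\{x\}^{+4n}$ is $t$-regular.*

*(c) At most a fraction $\eta$ of the nodes of a $t$-regular box lie in $Z^{t-1}$.*

The proof is in Appendix A.

### 3.2 Speed of propagation

A *wake-up path* is a path $x_0,\dots,x_\nu$ together with increasing wake-up times of $x_1,\dots,x_\nu$. Consider self-avoiding wake-up paths of $\nu$ steps that end at a given node by time $\nu/(20d)$. The probability that one exists is at most
$$(2d)^\nu\,\frac{(\nu/20d)^\nu}{\nu!}\le2^{-\nu}. \tag{3.2}$$
In particular, the process is well defined by its graphical construction.

For a box $X$, let $[X]_S$ be the final set of ordinary $r$-neighbor bootstrap percolation on $X$, started from the seeds of color $S$ in $X$. Suppose that a node of $X\setminus[X]_S$ takes color $S$. It then has $r$ neighbors of color $S$, and one of them is outside $[X]_S$. Iterating, we obtain:

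> **(3.3)** A node of $X\setminus[X]_S$ that has color $S$ at time $u$ is the end of a self-avoiding wake-up path that is completed by time $u$, starts outside $X$, and otherwise lies in $X$.

### 3.3 Brief overview of the proofs

Theorem 4.2 shows that one color fills everything outside $Z^2$ in time about $N_\lambda(p)$, for every obstacle system. By (3.3), up to that time black is confined to its own closure in a box that is too small for it to nucleate. Lemmas 6.1 and 6.2 show that this closure fits inside an obstacle system. Together these give the local victory of red in Theorem 6.3, from which Theorem 2.1 follows.

## 4. Analysis of one color among obstacles: main results

Fix an obstacle system. The first result is deterministic. Part (b) is the self-improvement principle: a set of inactive nodes confined to the large enlargement $Z^{2d}$ is in fact confined to a small one.

**Proposition 4.1.** *Let $X$ be a $(2d+2)$-regular box of width $n$, and let $1\le s\le2d$.*

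*(a) Every cluster of $X\cap Z^{2d}$ has diameter less than $n/4$.*

*(b) Let $H\subseteq X\cap Z^{2d}$. Suppose that each node of $H\setminus Z^s$ has two long axes along which it has no neighbor in $X\setminus H$. Then $H\subseteq Z^{s+1}$.*

Now let $A$ contain each node of $\mathbb Z^d$ independently with probability $p$. For a $d$-dimensional cube $Q$ define
$$O_0=A\setminus Z^1,\qquad O_{\nu+1}=O_\nu\cup\{y\in Q\setminus Z^1:\ y\text{ has at least }r\text{ neighbors in }O_\nu\}.$$

**Theorem 4.2.** *Let $a>\lambda$. If $w$ is large enough and $\gamma>0$ is small enough, there are $\delta,p_0>0$ such that the following holds for all $p\le p_0$ and all obstacle systems. Put $\ell=\lceil N_a(p)\rceil$, and let $Q$ be a cube of side $\ell$ that meets no $Z_j^{5d}$ with $L_{j+1}>\ell^\gamma$. Then, with probability at least $1-\exp(-\ell^\delta)$,*
$$Q\setminus Z^2\subseteq O_\nu\qquad\text{for }\nu=\lfloor\ell^{1+2d\gamma}\rfloor .$$

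## 5. Proofs for the Analysis among Obstacles

### 5.1 Proof of Proposition 4.1

#### 5.1.1 Main conceptual steps

Step 1 removes the boundary of $X$ by reflection. Step 2 shows that a long path spends little time in obstacles, which gives (a). Step 3 uses this to pass a monotone surface through any node outside $Z^{s+1}$, well away from $Z^s$. Step 4 shows that $H$ cannot meet such a surface.

#### 5.1.2 Detailed proof

**Step 1.** Let $X$ be a $k$-box, and identify the coordinate flat that it spans with $\mathbb Z^k$. Partition $\mathbb Z^k$ into *tiles*, namely $X$ and its successive mirror images. Let $\pi:\mathbb Z^k\to X$ be the folding map. It is an isometry on each tile and does not increase distances. It sends neighbors along an axis either to neighbors along that axis or to the same node.

To form an *$s$-island of level $j$*, take a cube of $Z_j^s$ that meets $X$, copy its intersection with $X$ into one tile, and add all nodes of $\mathbb Z^k$ within distance $d$. An island is a box, and any two of its nodes are joined inside it by a path of at most $4dL_j(s)$ steps.

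If such an island exists, regularity gives $L_j(s+2)\le n$. The $d$-neighborhood of a path of at most $L_j(s+1)$ steps then has diameter at most $n$, so it meets at most $2^d$ tiles. By (3.1), the path meets at most $8^d$ of the $s$-islands of level $j$.

**Step 2.** An *itinerary* is a finite sequence of moves, each of which is a step $-e_i$ or a *jump* between two nodes of one $s$-island. By taking shortcuts we may assume that each island is used for at most one jump. Replace each jump by a shortest path inside its island, and let $\nu\ge1$ be the number of steps of the resulting path. We claim:

> **(5.1)** If $\nu\ge L_j(s+1)/2$ for every level $j$ at which a jump is made, then fewer than $\nu/2$ steps come from jumps.

By Step 1, the number of jumps of level $j$ is at most $8^d\lceil\nu/L_j(s+1)\rceil\le3\cdot8^d\nu/L_j(s+1)$. So the number of steps that come from jumps is at most
$$\sum_j\frac{12d\,8^d\,\nu}{w_j}=\frac{24d\,8^d}{w}\,\nu<\frac\nu2 .$$

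Apply (5.1) with $2d$ in place of $s$. Two distinct nodes of a cluster of $\pi^{-1}(Z^{2d})$ are joined by an itinerary made of jumps alone. The hypothesis of (5.1) must therefore fail, so $\nu<L_j(2d+1)/2\le n/4$ for some level $j$. Hence the clusters of $\pi^{-1}(Z^{2d})$ have diameter less than $n/4$. This proves (a).

**Step 3.** Suppose that $x\in H\setminus Z^{s+1}$, and let $\tilde H$ be the cluster of $x$ in $\pi^{-1}(H)$. It is finite by Step 2. Call an axis *full* at $y$ if both neighbors of $y$ along it lie in $\tilde H$. By hypothesis, each $y\in\tilde H$ with $\pi(y)\notin Z^s$ has two full axes.

Let $\mathcal D$ be the set of nodes reachable from $x$ by itineraries, including $x$ itself. It is closed under the steps $-e_i$. We claim that $x+\mathbf 1\notin\mathcal D$.

A path from $x$ to $x+\mathbf 1$ has more upward than downward steps, and all upward steps come from jumps. On the other hand, since $x\notin Z^{s+1}$, every $s$-island of level $j$ is at distance at least $L_j(s+1)-L_j(s)-d\ge L_j(s+1)/2$ from $x$. Such a path would contradict (5.1).

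It follows that $h(y)=\min\{t\in\mathbb Z:y-t\mathbf 1\in\mathcal D\}$ is finite, and that
$$h(x)=0,\qquad 0\le h(y+e_i)-h(y)\le1 . \tag{5.2}$$
If $\pi(y)\in Z^s$, then $y-d\mathbf 1$ and $y+d\mathbf 1$ lie in one island. Both or neither are in $\mathcal D$, so $|h(y)|\ge d\ge k$. Hence every $y\in\tilde H$ with $|h(y)|<k$ has two full axes.

**Step 4.** We prove the following by induction on $k$. *Let $h:\mathbb Z^k\to\mathbb Z$ have increments as in (5.2). Let $\tilde H$ be a finite set in which every node with $|h|<k$ has two full axes. Then $|h|\ge k$ on $\tilde H$.* Since $h(x)=0$, this gives a contradiction and proves (b).

For $k=1$ no node has two axes, so the statement holds. Let $k\ge2$ and suppose that it fails. Let $\Pi$ be the lowest hyperplane $\{y_k=\text{const}\}$ containing a node of $\tilde H$ with $|h|<k$.

If $y\in\tilde H\cap\Pi$ and $|h(y)|<k-1$, then $|h(y-e_k)|<k$, so $y-e_k\notin\tilde H$. The two full axes of $y$ therefore lie in $\Pi$. By induction, $|h|\ge k-1$ on $\tilde H\cap\Pi$.

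So some node of $\tilde H\cap\Pi$ has $|h|=k-1$. By symmetry assume $h=k-1$, and choose such a node $y$ with the least coordinate sum. For $i<k$, the node $y-e_i$ has $h=k-2$ or $h=k-1$, and in neither case is it in $\tilde H$. Thus $y$ has at most one full axis, a contradiction. ∎

### 5.2 Further notation and auxiliary results

Put $m=d-r\ge1$. For $m\le k\le d$ set
$$s_k=1+2(d-k),\qquad t_k=2d+3k .$$
Call a $k$-box *regular* if it is $t_k$-regular, and call a node *$k$-free* if it is outside $Z^{t_k-1}$. By Lemma 3.1(c), at least a fraction $1-\eta$ of the nodes of a regular $k$-box are $k$-free. For $k>m$, a $k$-free node and its neighbors are outside $Z^{t_{k-1}+1}$.

From now on boxes are oriented: along each short axis one direction is the *front* and the other is the *rear*. A set $H\subseteq\mathbb Z^d$, to be thought of as the inactive nodes, is *admissible* for a $k$-box $X$ if:

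- **(A1)** each node of $(H\cap X)\setminus Z^1$ has at most $r-1$ neighbors outside $H$;
- **(A2)** $H\cap A\cap X^{+1}\subseteq Z^1$;
- **(A3)** no node of $X\setminus Z^{s_k}$ has a rear neighbor in $H$.

We say that $H$ *clears* $X$ if $H\cap X\subseteq Z^{s_k+1}$. Both notions pass to smaller $k$-boxes inside $X$ with the same orientation. Let $\mathcal C(X)$ be the event that every set admissible for $X$ clears $X$. This event is increasing in $A$ and depends only on $A\cap X^{+1}$.

A *layer* of $X$ is a face of $X$ moved one step outward. It is a $(k-1)$-box. It inherits the orientation of $X$, and the rear of its new short axis points toward $X$.

**Lemma 5.1.** *Let $k>m$, and let $F$ be a layer of a $k$-box $X$ such that $X\cup F$ is $(2d+2)$-regular. Suppose that $H$ is admissible for $X\cup F$ and clears $X$. Then $H$ is admissible for $F$. If $H$ also clears $F$, it clears $X\cup F$.*

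*Proof.* Since $s_{k-1}=s_k+2$, the new rear neighbor of a node of $F\setminus Z^{s_{k-1}}$ lies in $X\setminus Z^{s_k+1}$, and so is not in $H$. The other conditions are inherited.

If $H$ clears $F$, then $H'=H\cap(X\cup F)$ is contained in $Z^{s_k+3}\subseteq Z^{2d}$. By (A1) and (A3), each node of $H'\setminus Z^{s_k}$ has at most $r-1-(d-k)\le k-2$ neighbors outside $H$ along the long axes. Proposition 4.1(b) now gives $H'\subseteq Z^{s_k+1}$. ∎

The inequality $r-1-(d-k)\le k-2$ is where $r<d$ enters.

Let $k>m$, and let $X_0\subseteq X$ be $k$-boxes. Assume that $X$ is balanced and that $X_0$ is a cube containing a node outside $Z^{t_{k-1}+1}$. Grow $X_0$ into $X$ one layer at a time, always lengthening a shortest side that is not yet full. We call this a *filling sequence*.

All its boxes and layers are balanced, and they are near-cubes if $X$ is. By Lemma 3.1(b) they are $t_{k-1}$-regular, so the layers are regular. Lemma 5.1 gives:

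> **(5.3)** If $H$ is admissible for $X$ and clears $X_0$, and $\mathcal C(F)$ holds for every layer $F$ of the filling sequence, then $H$ clears $X$.

### 5.3 Proof of Theorem 4.2

#### 5.3.1 Main conceptual steps

Step 1 shows that one well-placed seed clears a box of dimension $m+1$. Step 2 estimates the cost of clearing a box of dimension $m+2$, and is the source of $\lambda$. Step 3 climbs to dimension $d$, at the price of one exponential per dimension. Step 4 bounds the number of rounds. All estimates are uniform in the obstacle system, the box and its orientation.

#### 5.3.2 Detailed proof

**Step 1.** For an $m$-box $F$, the event $\mathcal C(F)$ always holds. Indeed, each node of $F\setminus Z^{s_m}$ has $r$ rear neighbors outside $H$ by (A3), so it is outside $H$ by (A1).

Next let $F$ be a balanced $(m+1)$-box, and let $H$ be admissible for $F$. Let $y\in F$ be $(m+1)$-free or a neighbor of an $(m+1)$-free node. We claim:

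> **(5.4)** If $y$ or one of its front neighbors is in $A$, then $H$ clears $F$.

We have $y\notin Z^{t_m+1}$. So neither $y$ nor its neighbors are in $Z^1$, and the $r-1$ rear neighbors of $y$ are outside $H$. By (A1) and (A2), $y\notin H$. Now apply (5.3) with $X_0=\{y\}$.

Since $m+1=\kappa\ge2$, a regular near-cube $(m+1)$-box $F$ of width $n\ge2/p$ satisfies
$$\mathbb P(\mathcal C(F)^c)\le(1-p)^{n^\kappa/2}\le e^{-n}. \tag{5.5}$$

**Step 2.** Let $k=m+2$, and let $X$ be a near-cube $k$-box containing a $k$-free node $x$. We show that
$$-\log\mathbb P(\mathcal C(X))\le\big(k\lambda(1-\eta)^{-1/\kappa}+o(1)\big)\,p^{-1/\kappa}. \tag{5.6}$$

Put $b=\lceil p^{-1/(2k\kappa)}\rceil$. Choose nested $k$-boxes $x\in X_1\subseteq X_2\subseteq\dots\subseteq X$, where each side of $X_j$ is the minimum of $jb$ and the corresponding side of $X$. If $X_j\ne X$, then $X_j$ is a cube of side $jb$. We pass from $X_j$ to $X_{j+1}$ by at most $2k$ *runs* of parallel layers, one run for each face, with at most $kb$ layers in all.

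The boxes and layers that occur have sides between $jb$ and $2jb$, and they lie within distance $2jb$ of $x$. By Lemma 3.1(b) they are $t_{k-1}$-regular. So in each layer we can select exactly $M_j=\lceil(1-\eta)(jb)^\kappa\rceil$ nodes that are $(m+1)$-free.

Call a layer *seeded* if a selected node is in $A$. This has probability $u=1-(1-p)^{M_j}$. Call it *primed* if $A$ contains a selected node or a front neighbor of one along any of the $r-2$ short axes of $X$. This has probability $v=1-(1-u)^{r-1}$. Distinct layers involve disjoint sets of nodes, all outside $X_1$.

Call a run *passable* if its last layer is primed and every unprimed layer is followed by a seeded one. Suppose that $X_1\subseteq A$ and that all runs are passable. Then every admissible $H$ clears $X_1$, and it clears the successive boxes by Lemma 5.1 and (5.4). For a primed layer we use (5.4) at a selected node. For an unprimed layer we use it at the node just behind the seed of the next layer. So $\mathcal C(X)$ holds.

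Let $f_\nu$ be the probability that a run of $\nu$ layers is passable. Then
$$f_0=1,\qquad f_1=v,\qquad f_\nu=vf_{\nu-1}+(1-v)u\,f_{\nu-2}.$$
Since $v\le\beta(u)\le1$, induction and (2.1) give $f_\nu\ge v\beta(u)^{\nu-1}\ge u\beta(u)^\nu$.

Put $c=(1-\eta)p$ and $g_0(z)=-\log(1-e^{-z})$. Both $g$ and $g_0$ are decreasing, so
$$
\begin{aligned}
-\log\mathbb P(\mathcal C(X))&\le b^k\log\frac1p+\sum_{j\ge1}\Big(kb\,g\big(c(jb)^\kappa\big)+2k\,g_0\big(c(jb)^\kappa\big)\Big)\\
&\le b^k\log\frac1p+c^{-1/\kappa}\Big(k\lambda+\frac{2k}b\int_0^\infty g_0(z^\kappa)\,dz\Big).
\end{aligned}
$$
The first term is $o(p^{-1/\kappa})$, the integral is finite, and $b\to\infty$. This proves (5.6).

**Step 3.** Choose numbers $\lambda<a_0<a_{m+2}<\dots<a_d=a$. Take $w$ so large that $\lambda(1-\eta)^{-1/\kappa}<a_0$. Take $\gamma\le1/4$ so small that $a_0/a_{m+2}\le1-2\gamma$. Set $\ell_{m+1}=2/p$ and $\delta_{m+1}=1$. For $m+2\le k\le d$ set
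$$\ell_k=\exp_{(k-m-1)}\big(a_kp^{-1/\kappa}\big),\qquad\delta_k=\gamma\delta_{k-1}/2 .$$
Then $\ell_d=N_a(p)$, and $\ell_{k-1}\le\ell_k^\gamma$ for small $p$. We prove the following for small $p$.

- **(I$_k$)** Every near-cube $k$-box $X$ containing a $k$-free node has $\mathbb P(\mathcal C(X))\ge\ell_k^{-k(1-2\gamma)}$.
- **(II$_k$)** Every regular near-cube $k$-box $X$ of width $n\ge\ell_k$ has $\mathbb P(\mathcal C(X)^c)\le\exp(-n^{\delta_k})$.

Statement (II$_{m+1}$) is (5.5), and (I$_{m+2}$) follows from (5.6).

*(I$_k$) and (II$_{k-1}$) imply (II$_k$).* Cover at least half of $X$ by $k$-dimensional cubes of side $\bar n=\lceil n^\gamma\rceil$ at mutual distance at least $3$. Since $\eta\le1/4$, at least $c_1n^{k(1-\gamma)}$ of them contain a $k$-free node, for a constant $c_1>0$. Their events $\mathcal C$ are independent. By (I$_k$) and $n\ge\ell_k$,
$$\mathbb P(\text{none of these cubes satisfies }\mathcal C)\le\exp(-c_1n^{k\gamma}). \tag{5.7}$$

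Fix a filling sequence from each of these cubes to $X$. Together they have $O(n^{k+1})$ layers, each a regular near-cube of width at least $\bar n\ge\ell_{k-1}$. By (II$_{k-1}$), all these layers satisfy $\mathcal C$ except with probability $O(n^{k+1})\exp(-n^{\gamma\delta_{k-1}})$. Now (5.3) gives (II$_k$).

*For $k\ge m+3$, (I$_{k-1}$) and (II$_{k-1}$) imply (I$_k$).* Take a filling sequence from a $k$-free node $x$ to $X$. It has at most $2k$ layers of each width. Each layer is regular and so contains a $(k-1)$-free node.

Apply (I$_{k-1}$) to the layers of width less than $\ell_{k-1}$. By (II$_{k-1}$), the other layers all satisfy $\mathcal C$ with probability at least $1/2$. Require also that $x\in A$. By (5.3) and the Harris inequality,
$$\mathbb P(\mathcal C(X))\ge\frac p2\exp\big(-2k^2\ell_{k-1}\log\ell_{k-1}\big).$$
For small $p$ we have $\log\ell_k\ge\ell_{k-1}^{a_k/a_{k-1}}$. So the right side exceeds $1/\ell_k$, which gives (I$_k$).

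**Step 4.** Put $\bar n=\lceil\ell^\gamma\rceil$. By hypothesis, every box in $Q$ of width at least $\bar n$ is $5d$-regular. We use (5.7) with $k=d$, and (II$_{d-1}$) with a union bound. For a suitable $\delta>0$, both of the following hold with probability at least $1-\exp(-\ell^\delta)$:

- some $d$-dimensional cube $Q_0\subseteq Q$ of side $\bar n$ satisfies $\mathcal C$;
- every $(d-1)$-dimensional cube of side $\bar n$ in $Q$ satisfies $\mathcal C$, in both orientations.

Let $X\subseteq Q$ be a $d$-box. Start from $O_\nu$ and update only nodes of $X\setminus Z^1$ until nothing changes. The resulting set is contained in $O_{\nu+|X|}$, and its complement is admissible for $X$. As $s_d=1$, it follows that $Q_0\setminus Z^2\subseteq O_{\bar n^d}$.

Now suppose that $Q'\setminus Z^2\subseteq O_\nu$ for a cube $Q'$ of side $\bar n$, and that $Q''=Q'\pm e_i\subseteq Q$. Apply the same observation to $X=Q'\cup Q''$. Lemma 5.1 gives $Q''\setminus Z^2\subseteq O_{\nu+2\bar n^d}$.

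Every cube of side $\bar n$ in $Q$ is reached from $Q_0$ in at most $d\ell$ such shifts. The number of rounds used is at most $(1+2d\ell)\bar n^d\le\ell^{1+2d\gamma}$. ∎

## 6. Analysis of the competition: main results

The first lemma turns rare local events into an obstacle system.

**Lemma 6.1.** *There is $\zeta^*=\zeta^*(d,w)>0$ with the following property. Let $\zeta\le\zeta^*$ and $\zeta_j=\zeta\exp(-(3/2)^j)$. Suppose that the nodes carry independent random variables. Suppose also that each $j$-cell $Q$ carries an event $E(Q)$ of probability at most $\zeta_j/2$, determined by the variables in $Q^{+L_j}$.*

*Then there is an obstacle system, determined by these events, such that almost surely $Q^{+1}\subseteq Z^1$ whenever $E(Q)$ occurs. Moreover, for all $n,\rho,M\ge1$,*
$$\mathbb P(0\in Z^2)\le C\zeta,\qquad \mathbb P\big(\Lambda_n\text{ meets some }Z^{5d}_j\text{ with }L_{j+1}>\rho\big)\le C_M\,n^d\rho^{-M}, \tag{6.1}$$
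*where $C$ depends only on $d$ and $w$, and $C_M$ depends also on $M$.*

To control the loser we use the lower bound of Balogh, Bollobás, Duminil-Copin and Morris [2, Theorems 2 and 27], in the case without thickened directions.

> **(6.2)** For every $a'\in(0,\lambda)$ there is a constant $c_0$ with the following property. Run $r$-neighbor bootstrap percolation on $\{1,\dots,N\}^d$ with seed density at most $(a'/\log_{(r-1)}N)^\kappa$. The probability that the final set has a cluster of diameter at least $c_0\log N$ tends to $0$ as $N\to\infty$.

Applied at all smaller scales, this gives an exponential tail.

**Lemma 6.2.** *With $a'$ and $c_0$ as above, there is $K_0$ such that for every color $S$, every $d$-box $X$ and every integer $K$ with $K_0\le K\le c_0\log N_{a'}(p_S)$,*
$$\mathbb P\big([X]_S\text{ has a cluster of diameter at least }K\big)\le|X|\,(4K)^de^{-dK/c_0}.$$

Both lemmas are proved in Appendix A.

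Given that a node is not a black seed, it is a red seed with probability at least $p$. We may therefore construct, node by node, a set $A$ of density $p$ that is independent of the black seeds and whose non-black nodes are all red seeds.

**Theorem 6.3.** *Let $\alpha<1$ and $\varepsilon>0$. For a suitable $w$, any fixed $\zeta\le\zeta^*$ and all small $p$, there exist:*

- *an integer $n$ with $N_\lambda(p)\le n\le N_{\lambda+\varepsilon}(p)/7$;*
- *a random obstacle system satisfying (6.1);*
- *an event $\mathcal G$ with negligible complement, determined by the seeds, the clocks and the set $A$ inside $\Lambda_{3n}$.*

*On $\mathcal G$, the box $\Lambda_n$ is $5d$-regular and every node of $\Lambda_n\setminus Z^2$ is red at time $n$.*

## 7. Proofs for the Analysis of the Competition

### 7.1 Proof of Theorem 6.3

#### 7.1.1 Main conceptual steps

Step 1 chooses a scale that is super-critical for red and sub-critical for black. Step 2 encloses the black closure in an obstacle system. Step 3 defines $\mathcal G$. Step 4 compares red with the process of Theorem 4.2.

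#### 7.1.2 Detailed proof

**Step 1.** Since $\alpha<1$, we can choose $a'<\lambda<a$, and then $w$ and $\gamma$ as in Theorem 4.2, with
$$a(1+4d\gamma)<\min\{a'\alpha^{-1/\kappa},\ \lambda+\varepsilon\}.$$
Put $\ell=\lceil N_a(p)\rceil$, $n=\lceil\ell^{1+3d\gamma}\rceil$ and $K^*=\lfloor c_0\log N_{a'}(p_B)\rfloor$. For small $p$,
$$7n\le\ell^{1+4d\gamma}\le\min\{N_{a'}(p_B),\ N_{\lambda+\varepsilon}(p)\}. \tag{7.1}$$

**Step 2.** For a $0$-cell $Q$, let $E(Q)$ be the event that its node is a black seed in $\Lambda_{3n}$. For a $j$-cell $Q$ with $j\ge1$ and $L_{j-1}<K^*$, let $E(Q)$ be the event that $[Q^{+L_j}\cap\Lambda_{3n}]_B$ has a cluster of diameter at least $L_{j-1}$. For all other cells let $E(Q)$ be empty.

We have $L_j\ge2^j$ and $\log L_j=O(j^2)$. So Lemma 6.2 gives $\mathbb P(E(Q))\le\zeta_j/2$ for all $j\ge j_0$, with $j_0$ independent of $p$. For $j<j_0$ the same bound holds for small $p$, because $E(Q)$ requires a black seed in $Q^{+L_j}$. Take the obstacle system given by Lemma 6.1.

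Each cluster of $[\Lambda_{3n}]_B$ is generated by its own seeds. A one-node cluster is a seed. A cluster with diameter in $[L_{j-1},L_j)$ and less than $K^*$ causes $E(Q)$ for every $j$-cell $Q$ that it meets. Hence, if all clusters have diameter less than $K^*$,
$$\big([\Lambda_{3n}]_B\big)^{+1}\subseteq Z^1 . \tag{7.2}$$

**Step 3.** Put $T=n/(20d)$ and $\Delta=\log^2\ell$. Let $\mathcal G$ be the intersection of the following events.

1. All clusters of $[\Lambda_{3n}]_B$ have diameter less than $K^*$.
2. $\Lambda_n$ meets no $Z_j^{5d}$ with $L_{j+1}>\ell^\gamma$.
3. The conclusion of Theorem 4.2 holds for every cube $Q\subseteq\Lambda_n$ of side $\ell$.
4. No self-avoiding wake-up path of $n$ steps in $\Lambda_{3n}$ is completed by time $T$.
5. Every node of $\Lambda_n$ wakes up in each interval $(\nu\Delta,(\nu+1)\Delta]$ with $0\le\nu\le\ell^{1+2d\gamma}$.

By Lemma 6.2 and (7.1), event 1 fails with probability $O((\ell^{-d\gamma}\log\ell)^d)$. Event 2 is handled by (6.1). The set $A$ is independent of the obstacle system, so on event 2, event 3 fails with probability at most $(3n)^d\exp(-\ell^\delta)$. Event 4 is handled by (3.2), and event 5 fails with probability $O(n^{d+1}e^{-\Delta})$.

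As $\ell\ge\exp(ap^{-1/\kappa})$, all these probabilities are negligible. Event 2 implies that $\Lambda_n$ is $5d$-regular.

**Step 4.** Assume $\mathcal G$. By (3.3) and event 4, every node of $\Lambda_{n+1}$ that is black at time $T$ lies in $[\Lambda_{3n}]_B$. By (7.2), up to time $T$ no node of $\Lambda_n\setminus Z^1$ is black or has a black neighbor.

Fix a cube $Q\subseteq\Lambda_n$ of side $\ell$. The nodes of $O_0\cap Q^{+1}$ are red seeds. Before time $T$, a node of $Q\setminus Z^1$ with $r$ red neighbors is red after its next wake-up. Since $\ell^{1+2d\gamma}\Delta\le T$, event 5 and induction show that $O_\nu\cap Q^{+1}$ is red at time $\nu\Delta$ for all $\nu\le\ell^{1+2d\gamma}$.

By event 3, $Q\setminus Z^2$ is red at time $T\le n$. These cubes cover $\Lambda_n$. ∎

### 7.2 Proof of Theorem 2.1

**Part (i).** Only the last inequality needs proof. Put $\rho=\lceil p^{-1/(4d)}\rceil$. We use Theorem 6.3, (6.1) and a union bound over pairs of nodes. Except with probability $O(p^{3/2})$, the event $\mathcal G$ holds, $\Lambda_\rho$ is $5d$-regular, and $\Lambda_\rho$ contains at most one black seed. We show that the origin then turns red unless it is that seed.

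This is clear if $0\notin Z^2$. Otherwise let $Y$ be the cluster of the origin in $\Lambda_\rho\cap Z^2$. By Proposition 4.1(a) it has diameter at most $\rho/2$. Its outside neighbors are therefore not in $Z^2$, and they all turn red. Since $r\ge2$ and $Y$ has at most one black seed, no other node of $Y$ ever turns black.

Suppose that some nodes of $Y$ stay white forever. Take one at the greatest $\ell_1$-distance from the black seed, or from the origin if $Y$ has no black seed. At least $d$ of its neighbors are farther away, and these all turn red. It has at most one black neighbor. Red thus leads by at least $d-1\ge r$, so the node turns red, a contradiction.

**Part (ii).** On $\mathcal G$, Proposition 4.1(a) shows that the clusters of $\Lambda_n\cap Z^2$ have diameter at most $n/2$. So no path of never-red nodes leads from $\Lambda_{\lfloor n/4\rfloor}$ to the outside of $\Lambda_n$.

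Tile $\mathbb Z^d$ by translates of $\Lambda_{\lfloor n/4\rfloor}$, and call a tile bad if the corresponding translate of $\mathcal G$ fails. The range of dependence between tiles is bounded uniformly in $p$, and the probability of being bad tends to $0$. By [20], for small $p$ the bad tiles almost surely do not percolate. An infinite never-red path would visit only bad tiles, so none exists.

**Part (iii).** By Theorem 6.3 and (6.1), $\mathbb P(\tau>N_{\lambda+\varepsilon}(p))\le C\zeta+o(1)$. Since $\zeta$ is arbitrary, this gives the upper bound.

For the lower bound take $a'\in(\lambda-\varepsilon,\lambda)$ and $n'=\lfloor N_{a'}(p)/3\rfloor$. By (3.2) and (3.3), it suffices to show that
$$\mathbb P\big(0\in[\Lambda_{n'}]_R\big)\to0 . \tag{7.3}$$
By (6.2), with probability tending to one all clusters of $[\Lambda_{n'}]_R$ have diameter less than $c_0\log N_{a'}(p)$. A cluster of diameter $K$ containing the origin lies in $\Lambda_K$ and is generated by its own seeds. By Lemma 6.2, for any fixed $K_1\ge K_0$ the probability in (7.3) is at most
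$$o(1)+(2K_1+1)^dp+\sum_{K\ge K_1}(2K+1)^d(4K)^de^{-dK/c_0}.$$
Let $p\to0$ and then $K_1\to\infty$. ∎

### 7.3 Proof of Theorem 2.3

The origin can be active by round $n'$ only if it lies in the unpolluted closure of the seeds in $\Lambda_{n'}$. So (7.3) gives the lower bound.

For the upper bound choose $a$, $w$ and $\gamma$ as in Theorem 4.2, with $a(1+3d\gamma)<\lambda+\varepsilon$. Choose $\zeta\le\zeta^*$ with $C\zeta\le\varepsilon$, and let $q_0=\zeta/(2e)$. Apply Lemma 6.1, letting $E(Q)$ for a $0$-cell mean that its node is closed, with no events at higher levels.

Construct $A$ independently of the closed nodes, so that its non-closed nodes are seeds. Let $Q$ be a cube of side $\ell=\lceil N_a(p)\rceil$ containing the origin. The active set after $\nu$ rounds contains $O_\nu$. By (6.1), the hypothesis of Theorem 4.2 holds with probability tending to one, and $0\notin Z^2$ with probability at least $1-\varepsilon$. The theorem follows. ∎

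## 8. Conclusions

On $\mathbb Z^d$, a fixed relative advantage in seeds decides the competition exactly when $2\le r<d$. For $r=1$ there is no nucleation barrier to amplify the advantage. For $r\ge d$ the loser's seeds are enough to stop the winner.

The case $\alpha=1$ with $2\le r<d$ is not settled here. It would be interesting to know whether the two colors then fill almost all of the lattice, and how wide the window around $\alpha=1$ is.

## Appendix A. Proofs of Lemmas 3.1, 6.1 and 6.2

**Lemma 3.1.** Part (a) is immediate. For (b), if the box met $Z_j^t$ with $L_j(t)>n$, then $x$ would be within distance $5L_j(t)\le L_j(t+1)$ of $P_j$.

For (c), consider a maximal segment of the box along a long axis, with $n'$ nodes. If it meets $Z_j^{t-1}$, then $L_j(t)\le n'$. Cut it into at most $2n'/L_j(t)$ pieces with at most $L_j(t)$ nodes each. By (3.1) each piece meets at most $4^d$ cubes of $Z_j^{t-1}$, and each cube covers at most $3L_j(t-1)$ of its nodes. The covered fraction is at most $\sum_j6\cdot4^d/w_j=\eta$. ∎

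**Lemma 6.1.** Call a $0$-cell $Q$ bad if $E(Q)$ occurs. Call a $(j+1)$-cell $Q$ bad if $E(Q)$ occurs or if $Q$ contains two bad $j$-cells at distance more than $2L_j$.

Whether a $j$-cell $Q$ is bad depends only on the variables in $Q^{+L_j}$, so two such distant cells are independent. If $\zeta^*$ is small enough, then
$$\zeta_{j+1}/2+w_j^{10d^2}\zeta_j^2\le\zeta_{j+1}\qquad\text{for all }j.$$
By induction, a $j$-cell is bad with probability at most $\zeta_j$.

In each $(j+1)$-cell that is not bad but contains bad $j$-cells, put one node of one of them into $P_j$. All these bad cells lie within distance $4L_j$ of that node. Almost surely, every bad cell is contained in a larger cell that is not bad. Taking the smallest one shows that the $1$-neighborhood of the bad cell lies in $Z^1$.

A given node is in $P_j$ with probability at most $\zeta_j$. So $\Lambda_n$ meets $Z^{5d}_j$ with probability at most $(2n+2L_{j+1}+1)^d\zeta_j$. Since $\log L_j=O(j^2)$, summing over $j$ gives both bounds in (6.1). ∎

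**Lemma 6.2.** We use the argument of Aizenman and Lebowitz [1]. Build $[X]_S$ one node at a time, each new node being a seed or having $r$ earlier neighbors. At every stage each cluster is generated by its own seeds.

The first cluster of diameter at least $K$ consists of a new node $y$ and adjacent clusters of diameter at most $K-1$. It therefore lies in $\{y\}^{+K}$. So the probability in question is at most $|X|\xi$, where $\xi$ is the probability that $[\Lambda_K]_S$ has a cluster of diameter at least $K$.

Put $N=\lfloor e^{K/c_0}\rfloor$. Then $N\le N_{a'}(p_S)$, which means $p_S\le(a'/\log_{(r-1)}N)^\kappa$. The cube $\{1,\dots,N\}^d$ contains $M=\lfloor N/(2K+1)\rfloor^d$ disjoint translates of $\Lambda_K$. If $K_0$ is large, (6.2) gives $(1-\xi)^M\ge1/2$. Hence $\xi\le1/M\le(4K)^de^{-dK/c_0}$. ∎

## Appendix B. Proof of Theorem 2.2(i)

Put $\rho=p^{-1/d}$. Let $T(y,x)$ be the earliest time at which a wake-up path from $y$ reaches $x$. For fixed $y$, these times are distributed as in site first-passage percolation with exponential weights. The shape theorem [22, 19] gives a norm $\mu$ with the following property. For fixed $K,\delta>0$ and any given $y$, with probability tending to one,
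$$|T(y,x)-\mu(x-y)|\le\delta\rho\quad\text{for all }x\text{ at which either term is at most }K\rho. \tag{B.1}$$

Let $y$ be the seed with the least $\mu(y)$, with ties broken by a fixed order. Its color $S$ is red with probability $1/(1+\alpha)$. It suffices to show that the origin takes color $S$ with probability tending to one.

The seeds, rescaled by $\rho$, converge to a Poisson process. So, given $\varepsilon>0$, there are $K$ and $\delta<1$ such that the following hold with probability at least $1-\varepsilon$ for small $p$. We have $\mu(y)\le(K-1)\rho$, and every other seed $y'$ has $\mu(y')\ge\mu(y)+4\delta\rho$.

Condition on the seeds and put $u=\mu(y)+\delta\rho$. The following statements hold with probability tending to one.

- By (B.1), there is a wake-up path $y=x_0,\dots,x_\nu=0$ with times $u_1<\dots<u_\nu\le u$.
- Apply (B.1) from the origin to the clocks run backward from time $u$. This gives $\mu(x_i)\le u-u_i+\delta\rho$ for all $i\ge1$.
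- If a node $z$ within distance $1$ of some $x_i$ has the other color at time $u_i$, then $\mu(z-y')\le u_i+\delta\rho$ for a seed $y'$ of that color. Indeed, (3.2) excludes seeds outside $\Lambda_{K'\rho}$ for a large constant $K'$. The number of remaining seeds is tight, so (B.1) holds for all of them.

Such a node $z$ would give $\mu(y')\le\mu(y)+3\delta\rho+O(1)$, which is impossible. So at time $u_i$ neither $x_i$ nor any of its neighbors has the other color. By induction on $i$, the node $x_i$ has color $S$ at time $u_i$. ∎

## Appendix C. Proof of Theorem 2.2(ii)

We treat red; the proof for black is the same. We construct a set $H$ without red seeds in which every node is a black seed or has at most $d-1$ neighbors outside $H$. No node of such a set turns red. Otherwise an earlier node of $H$ would have turned red, and so on without end, contradicting (3.2). It remains to arrange that $0\in H$ with probability tending to one.

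**Good blocks.** Partition $\mathbb Z^d$ into cubic blocks of side $\ell=\lceil p^{-1/d}\log(1/p)\rceil$, indexed by $b\in\mathbb Z^d$. Call a block *good* if:

1. it contains a black seed;
2. none of its nodes is adjacent to two red seeds;
3. for each black seed $z$ in it, no red seed is adjacent to a node $z+te_i$ with $|t|\le(d+1)\ell$.

A block is bad with probability at most $e^{-\alpha p\ell^d}+O(p^2\ell^{d+1})$, which tends to $0$. The range of dependence between blocks is bounded.

**A slab of good blocks.** We adapt the dual construction of [8, 14]. On the lattice of blocks allow the steps $-e_i$ and $\mathbf 1-(d+1)e_i$. Allow also jumps between two blocks within distance $3$ of one bad block. Let $\mathcal D$ be the set reachable from $0$.

A step lowers the coordinate sum by one, and a jump raises it by at most $6d$. So a route of $\nu$ moves from $0$ to $\mathbf 1$ has at least $\nu/(6d+1)$ jumps. After shortcuts, these use distinct bad blocks. There are at most $C^\nu$ routes, and a fixed fraction of any set of blocks are mutually independent. A union bound gives $\mathbb P(\mathbf 1\in\mathcal D)\to0$.

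Assume $\mathbf 1\notin\mathcal D$, and put $h(b)=\min\{t\in\mathbb Z:b-t\mathbf 1\in\mathcal D\}$. Then $h$ is nondecreasing, $h(0)=0$, and
$$h(b+\mathbf 1)=h(b)+1,\qquad h\big(b+(d+1)e_i\big)\ge h(b)+1 . \tag{C.1}$$
If $b$ is bad, both or neither of $b\pm3\cdot\mathbf 1$ are in $\mathcal D$. Hence all blocks with $|h|\le2$ are good.

**The protected set.** Choose a black seed $z_b$ in each block with $|h(b)|=2$, and put
$$U=\bigcup_{h(b)=2}\{x:x\le z_b\},\qquad V=\bigcup_{h(b)=-2}\{x:x\ge z_b\}.$$
Let $H$ be $U\cap V$ with the red seeds removed.

By (C.1), a node in a block with $h\le1$ lies in $U$, together with all its neighbors. Likewise a node in a block with $h\ge-1$ lies in $V$, together with all its neighbors. Also, $U\cap V$ meets only blocks with $|h|\le2$. In particular, the origin is in $H$ unless it is a red seed.

Let $x\in H$ lie in block $c$. If $|h(c)|\le1$, then by condition 2 it has at most one neighbor outside $H$. Otherwise assume by symmetry that $h(c)=2$, and choose $b$ with $h(b)=2$ and $x\le z_b$. All neighbors of $x$ are in $V$, and every $x-e_i$ is in $U$. Moreover $x+e_i\in U$ whenever $x$ and $z_b$ differ in coordinate $i$. There are three cases.

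- If $x=z_b$, it is a black seed.
- If $x$ and $z_b$ differ in at least two coordinates, then $x$ has at most $d-2$ neighbors outside $U$, and at most one neighbor that is a red seed.
- If $x=z_b-te_i$ with $t\ge1$, then (C.1) and $h(c)=h(b)$ force $t\le(d+1)\ell$. By condition 3, no neighbor of $x$ is a red seed, and at most $d-1$ are outside $U$.

So $H$ has the required property. ∎
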